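\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Nonuniqueness for wave maps]{Hyperboloidal similarity coordinates and nonuniqueness of supercritical wave maps into every curved target}
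\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 3$ and every target manifold that is not flat, we construct finite-energy data for which the wave maps equation on $\R^{1,d}$ has a continuum of global solutions. In particular, uniqueness fails for the hyperbolic plane. The solutions obey the local conservation laws for energy and momentum, stay in an arbitrarily small ball of the target, and are continuous in time with values in $H^r$ for all $r<\frac d2$. They branch off a wave map with values in a geodesic that is asymptotically periodic in hyperboloidal similarity coordinates. The underlying instability is a parametric resonance, which we detect with a Fredholm determinant.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(M,g)$ be a smooth Riemannian manifold of dimension $n$. A map $u:\R^{1,d}\to M$ is called a wave map if it is stationary for the action
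\[ \int_{\R^{1,d}} g_{ab}(u)Q(u^a,u^b),\qquad Q(f_1,f_2):=\partial_tf_1\partial_tf_2-\nabla f_1\cdot\nabla f_2. \]
In a chart with Christoffel symbols $\Gamma^a_{bc}$, this means that
\begin{equation}
\label{eq:wm}
\Box u^a+\Gamma^a_{bc}(u)Q(u^b,u^c)=0,\qquad \Box:=\partial_t^2-\Delta.
\end{equation}
For smooth solutions, the tensor
\[ T_{\mu\nu}[u]:=g(\partial_\mu u,\partial_\nu u)-\tfrac12 \mathsf m_{\mu\nu}\,g(\partial^\lambda u,\partial_\lambda u),\qquad \mathsf m:=\mathrm{diag}(-1,1,\dots,1), \]
is divergence free and the energy $\int_{\R^d}T_{00}[u]dx$ is constant. The scaling $u\mapsto u(\lambda t,\lambda x)$ preserves the $\dot H^{d/2}$ norm. Hence the problem is energy-supercritical for $d\geq 3$, which we assume throughout.

At the critical regularity, the Cauchy problem is well posed for small data \cite{Tat05}, and for $d\geq 4$ uniqueness holds without auxiliary conditions \cite{MasPla12}. Large smooth solutions may blow up, however, and one is led to weak solutions of finite energy \cite{Sha88}. Shatah and Tahvildar-Zadeh \cite{ShaTah94} showed that these are not unique for $d=3$ and $M=\S^3$. Their example is self-similar. Inside the lightcone, a self-similar wave map is a harmonic map on hyperbolic space \cite{CazShaTah98}, and nonuniqueness comes from two harmonic maps with the same boundary values. By the maximum principle, this cannot happen if $M$ is a Cartan-Hadamard manifold or if the maps stay in a small ball, cf.~\cite{JagKau79}. To our knowledge, the following questions have remained open:
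\begin{itemize}
\item Are finite-energy wave maps into negatively curved targets, such as the hyperbolic plane, determined by their data?
\item For a general target, is uniqueness restored by the local conservation laws, combined with smallness of the image?
\end{itemize}
We show that the answer to both is no, in every supercritical dimension.

\subsection{Statement of the main result}
All our maps take values in one chart, so we regard them as $\R^n$-valued.

\begin{definition}
A \emph{conservative solution} is a map $u$ from $[0,\infty)\times\R^d$ to a compact subset of the chart such that $(u,\partial_tu)\in C([0,\infty),H^1\times L^2)$, and such that Eq.~\eqref{eq:wm} and $\partial^\mu T_{\mu\nu}[u]=0$ hold on $(0,\infty)\times\R^d$ in the sense of distributions.
\end{definition}

The energy and the momentum of a conservative solution are constant on $[0,\infty)$.

\begin{theorem}
\label{thm:main}
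Fix integers $m\geq d\geq 3$. Let $p\in M$ be a point where the curvature tensor is not zero, and let $\mc U$ be a neighborhood of $p$. Then there exist a chart centered at $p$ with domain in $\mc U$, a constant $\alpha_0>0$, and conservative solutions $u_\alpha$, $\alpha\in[-\alpha_0,\alpha_0]$, with the following properties.
\begin{enumerate}
\item The data $(u_\alpha,\partial_tu_\alpha)|_{t=0}$ do not depend on $\alpha$. They are smooth on $\R^d\setminus\{0\}$ and decay rapidly at infinity, along with all derivatives.
\item If $\alpha\neq\alpha'$, then $u_\alpha$ and $u_{\alpha'}$ differ on $[0,t_0]\times\R^d$ for every $t_0>0$.
\item For all $r<\frac d2$ we have
\[ (u_\alpha,\partial_tu_\alpha)\in C\big([0,\infty),H^r(\R^d)\times H^{r-1}(\R^d)\big). \]
Moreover, $|\partial u_\alpha(t,x)|\lesssim (t+|x|)^{-1}$ on bounded time intervals.
\item The map $u_0$ has values in a geodesic and is smooth away from $\{|x|=t\}$. The difference $u_\alpha-u_0$ belongs to $C^m([0,\infty)\times\R^d)$ and vanishes for $|x|\geq t$.
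\end{enumerate}
\end{theorem}

\begin{remark}
The assumption on the target cannot be dropped. If $M$ is flat near $p$, then Eq.~\eqref{eq:wm} is the free wave equation in suitable coordinates. In view of \cite{MasPla12}, the range $r<\frac d2$ is optimal for $d\geq 4$.
\end{remark}

\begin{remark}
By scaling, the energy can be made arbitrarily small, and so can the $H^r\times H^{r-1}$ norm of the data for any given $r\in[1,\frac d2)$. Our solutions are bounded but not continuous at the spacetime origin. We make no claim about continuous solutions, smooth data, or $d=2$.
\end{remark}

\subsection{Discussion}
The composition of a free wave $\phi$ with a geodesic is a wave map. Its linear perturbations solve
\begin{equation}
\label{eq:linintro}
\Box v+Q(\phi,\phi)R(\phi)v=0,
\end{equation}
where $R$ is the Jacobi operator along the geodesic. We look for a small, discretely self-similar $\phi$ for which Eq.~\eqref{eq:linintro} has a solution that grows out of the origin.

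Our framework is taken from Biernat, Donninger, and Sch\"orkhuber \cite{BieDonSch21}. To study the stability of blowup, they use coordinates that are both hyperboloidal and adapted to scaling, treat the linearized flow as a compact perturbation of a decaying free flow, and conclude with a Lyapunov-Perron argument. We apply this scheme to the future of a singular point, with
\[ (t,x)=e^s(h(y),y),\qquad h(y)=\sqrt{1+|y|^2}. \]
This height function differs from the one in \cite{BieDonSch21} and gives the classical Milne foliation. Discrete self-similarity becomes periodicity in $s$. The lightcone, where $\phi$ has limited regularity, moves to $|y|=\infty$, and all coefficients become smooth with bounded derivatives. Since the free flow decays exponentially, the same coordinates also yield global existence.

The origin of the instability can be seen heuristically on a surface of constant curvature $K\neq0$. For $\phi=\epsilon\cos t\cos x_1$, the normal component of Eq.~\eqref{eq:linintro} reads
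\[ \Box v+\tfrac12K\epsilon^2(\cos 2x_1-\cos 2t)v=0. \]
Separation of variables gives Mathieu's equation in $t$, with a growth rate close to $|K|\epsilon^2/8$ for either sign of $K$. The same effect is known in optics as oscillation by four-wave mixing \cite{YarPep77}. The difficulty is that we need a wave that decays in space, and nonself-adjoint spectra need not survive localization. We argue by contradiction. If all wide, small beams were stable, then the normalized logarithm of a Fredholm determinant would have a holomorphic limit near the whole positive axis. We compute this limit and find that it has a singularity at the Mathieu rate. The resulting unstable standing wave is then transplanted to hyperbolic space at high frequency.

\subsection{Related work}
Weak wave maps are unique for $d=1$, see Zhou \cite{Zho99}, and weak-strong uniqueness was studied by Struwe \cite{Str99}. Besides \cite{ShaTah94}, the results closest to ours are those of Germain \cite{Ger08,Ger09} on equivariant self-similar maps, of D'Ancona-Georgiev \cite{DanGeo04} on maps $\R^{1,2}\to\S^2$ below the energy regularity, and of Widmayer \cite{Wid15} on maps $\R^{1,3}\to\S^2$. In Widmayer's example, one of the solutions violates the local energy inequality. Nonuniqueness for semilinear wave equations is also the subject of a recent preprint by Qu-Zhang \cite{QuZha26}.

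Perturbations of smooth geodesic wave maps go back to Sideris \cite{Sid89}. The future stability of self-similar wave maps was studied by Bonk-Donninger \cite{BonDon26}, who use a forward version of hyperboloidal similarity coordinates, and by Sanwal-Sch\"orkhuber-Wallauch \cite{SanSchWal26}.

Several ideas come from other fields. The principle that an instability in similarity variables produces nonuniqueness is that of Jia-\v Sver\'ak \cite{JiaSve15}. Passing from an instability in physical variables to one in similarity variables by means of a large parameter is due to Vishik \cite{Vis18}, see also Albritton-Bru\'e-Colombo \cite{AlbBruCol22}. The latter works need an external force, whereas our background is an exact solution. Exponentially growing waves for localized time-periodic potentials were constructed by Colombini-Petkov-Rauch \cite{ColPetRau09}. Finally, proving the existence of resonances by playing trace asymptotics against bounds on a determinant is a familiar strategy in scattering theory, see e.g.~\cite{Chr99}.

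\subsection{Notation}
We write $\jb{x}:=\sqrt{1+|x|^2}$, $\partial:=(\partial_t,\nabla_x)$, and $\T:=\R/2\pi\Z$. The vector $e_1$ is the first element of the standard basis of $\R^n$ or $\R^d$. The relation $A\lesssim B$ stands for $A\leq CB$ with a constant $C$. Function spaces are scalar, vector, or matrix valued according to context, and they are complexified in spectral arguments.

The Fourier variables on $\T\times\R^d$ are $(\ell,\xi)\in\Z\times\R^d$, with the product of counting and Lebesgue measure, and $b(D)$ is the multiplier with symbol $b$. We denote the Schatten classes by $\mathfrak S_j$.

\section{Review of geodesic wave maps}

\subsection{Fermi coordinates}
The sectional curvatures determine the curvature tensor. Hence there is a unit vector $e\in T_pM$ whose Jacobi operator $\mathrm{Rm}(\cdot,e)e$ is not zero. We use Fermi coordinates along the geodesic with initial velocity $e$. We choose $\delta_0>0$ so small that a neighborhood of $\{|u|\leq2\delta_0\}$ parametrizes a subset of $\mc U$. The geodesic is $\sigma\mapsto\sigma e_1$ and we have
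\begin{equation}
\label{eq:fermi}
\Gamma^a_{bc}(\sigma e_1)=0.
\end{equation}
By Eq.~\eqref{eq:fermi} and the coordinate formula for the curvature,
\[ R(\sigma)^a{}_b:=\partial_b\Gamma^a_{11}(\sigma e_1) \]
is the matrix of the Jacobi operator in a parallel orthonormal frame. In particular, $R(\sigma)$ is real and symmetric, and $R(0)\neq0$.

Let $\phi$ be real with $\Box\phi=0$ and $|\phi|\leq\delta_0$. For $u=\phi e_1+v$ with $|v|\leq\delta_0$, Eq.~\eqref{eq:wm} is equivalent to
\begin{equation}
\label{eq:v}
\begin{split}
\Box v+Q(\phi,\phi)R(\phi)v={}&-Q(\phi,\phi)\big[\Gamma_{11}(\phi e_1+v)-R(\phi)v\big]\\
&-2\Gamma_{1c}(\phi e_1+v)Q(\phi,v^c)-\Gamma_{bc}(\phi e_1+v)Q(v^b,v^c).
\end{split}
\end{equation}

\subsection{Superpositions of plane waves}

\begin{definition}
For complex-valued $\beta\in C^\infty(\S^{d-1})$ and $\psi\in L^\infty(\R)$ we set
\[ \phi[\beta,\psi](t,x):=\Re\int_{\S^{d-1}}\beta(\omega)\psi(t-x\cdot\omega)d\omega. \]
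\end{definition}

\begin{lemma}
\label{lem:plane}
The function $\phi=\phi[\beta,\psi]$ solves $\Box\phi=0$ in the sense of distributions, is locally Lipschitz on $\{x\neq0\}$, and satisfies
\[ |\phi|\leq\|\beta\|_{L^1}\|\psi\|_{L^\infty},\qquad |\partial\phi(t,x)|\leq C_\beta\|\psi\|_{L^\infty}|x|^{-1}. \]
\end{lemma}

\begin{proof}
Only the gradient bound needs proof, and by mollification we may assume that $\psi$ is smooth. Each first derivative of $\phi$ is the real part of $\int\widetilde\beta(\omega)\psi'(t-x\cdot\omega)d\omega$, where $\widetilde\beta=\beta$ or $\widetilde\beta=-\omega_j\beta$. This integral equals $\int_{-1}^1q(c)\psi'(t-|x|c)dc$ with
\[ q(c):=(1-c^2)^{\frac{d-3}{2}}\int_{\S^{d-1}\cap x^\perp}\widetilde\beta\Big(c\tfrac{x}{|x|}+\sqrt{1-c^2}\,\omega'\Big)d\omega'. \]
The first factor is bounded and piecewise monotone because $d\geq3$. The second is a Lipschitz function of $\arccos c$. Thus, the supremum and the total variation of $q$ are bounded uniformly in $x$, and an integration by parts gives the claim.
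\end{proof}

\section{Free waves in hyperboloidal similarity coordinates}

\subsection{The coordinate system}
The map
\[ \eta(s,y):=e^s(\jb{y},y) \]
is a diffeomorphism from $\R\times\R^d$ onto the cone $\{t>|x|\}$. It pulls the Minkowski metric back to $e^{2s}(-ds^2+\mathsf h)$, where $\mathsf h^{jk}=\delta^{jk}+y^jy^k$. The manifold $\Hy^d:=(\R^d,\mathsf h)$ is hyperbolic space, with volume element $\jb{y}^{-1}dy$. We write $\nabla_\Hy$ and $\Delta_\Hy$ for its connection and Laplacian, and recall that
\[ -\Delta_\Hy\geq\varrho^2,\qquad\varrho:=\tfrac{d-1}{2}\geq1. \]
We identify functions on the cone with functions on $\R\times\Hy^d$. Then
\begin{equation}
\label{eq:boxH}
\begin{split}
e^{2s}\Box&=\partial_s^2+2\varrho\partial_s-\Delta_\Hy,\\
e^{2s}Q(f_1,f_2)&=\partial_sf_1\partial_sf_2-\mathsf h(\nabla_\Hy f_1,\nabla_\Hy f_2)=:Q_\Hy(f_1,f_2).
\end{split}
\end{equation}

If $l$ is a linear combination of $\jb{y},y^1,\dots,y^d$, then $\nabla_\Hy^2l=l\mathsf h$ and $|l|+|\nabla_\Hy l|\lesssim\jb{y}$. The phase of a plane wave is
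\begin{equation}
\label{eq:buse}
t-x\cdot\omega=e^{s+B_\omega(y)},\qquad B_\omega(y):=\log(\jb{y}-y\cdot\omega).
\end{equation}
The Busemann function $B_\omega$ satisfies $|\nabla_\Hy B_\omega|=1$ and $\nabla_\Hy^2B_\omega=\mathsf h-dB_\omega\otimes dB_\omega$. Hence each of its covariant derivatives of positive order is bounded, uniformly in $\omega$.

Fast decay as $s\to-\infty$ translates into regularity across the lightcone.

\begin{lemma}
\label{lem:ext}
Let $\Lambda>2m$ and suppose that $v\in C^m(\R\times\Hy^d)$ satisfies $|\partial_s^i\nabla_\Hy^jv|\lesssim e^{\Lambda s}$ for $i+j\leq m$. Then the extension of $v\circ\eta^{-1}$ by zero belongs to $C^m(\R^{1+d})$.
\end{lemma}

\begin{proof}
The Cartesian vector fields are, up to sign, the Minkowski gradients of the functions $e^sl$ with $l\in\{\jb{y},y^1,\dots,y^d\}$. Therefore they have the form $\pm e^{-s}(l\partial_s-\nabla_\Hy l)$. Since $\jb{y}=te^{-s}$ and $e^{2s}=t^2-|x|^2$, we obtain
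\[ |\partial^j(v\circ\eta^{-1})|\lesssim(e^{-s}\jb{y})^je^{\Lambda s}=t^j(t^2-|x|^2)^{\frac\Lambda2-j},\qquad 0\leq j\leq m. \]
The right-hand side tends to zero at every boundary point of the cone.
\end{proof}

\subsection{The free semigroup}
For integers $k\geq0$ we set
\[ \mc H^k:=H^{k+1}(\Hy^d)\times H^k(\Hy^d). \]
We use the standard properties of Sobolev spaces on manifolds of bounded geometry, see \cite{Tri92}, Chapter 7. The norms $\|(-\Delta_\Hy)^{k/2}f\|_{L^2}$ and $\sum_{j\leq k}\|\nabla^j_\Hy f\|_{L^2}$ are equivalent, $H^k$ embeds into $C_b^j$ for $k>j+\frac d2$, and the algebra property and Moser's estimates hold for $k>\frac d2$.

\begin{lemma}
\label{lem:S0}
The operator $\mb L_0(f_1,f_2):=(f_2,\Delta_\Hy f_1-2\varrho f_2)$ generates a strongly continuous semigroup $\mb S_0$ on $\mc H^k$, and $\|\mb S_0(s)\|\lesssim e^{-s/2}$ for $s\geq0$.
\end{lemma}

\begin{proof}
With $\Omega:=(-\Delta_\Hy-\varrho^2)^{1/2}$, the solution with data $(f_1,f_2)$ is
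\[ v(s)=e^{-\varrho s}\Big[\cos(s\Omega)f_1+\frac{\sin(s\Omega)}{\Omega}(f_2+\varrho f_1)\Big]. \]
The spectral theorem gives $\|\mb S_0(s)\|\lesssim(1+s)e^{-\varrho s}$.
\end{proof}

\section{Instability of small standing waves}
\label{sec:flat}

\noindent This section takes place on flat space. For $\Re z>0$ we set $\Box_z:=(\partial_t+z)^2-\Delta$. Its inverse on $L^2(\T\times\R^d)$ is the multiplier $G(z)$ with symbol
\[ G(z;\ell,\xi):=\frac{1}{(z+i\ell)^2+|\xi|^2}. \]

\begin{theorem}
\label{thm:flat}
For every $\delta\in(0,\delta_0]$ there exist $\beta\in C^\infty(\S^{d-1})$ with $\|\beta\|_{L^1}\leq\delta$ and $z_0\in\C$ with $\Re z_0>0$ such that $1+V_\beta G(z_0)$ has a nontrivial kernel in $L^2(\T\times\R^d)$. Here,
\[ V_\beta:=Q(\phi,\phi)R(\phi),\qquad\phi=\phi[\beta,e^{i\,\cdot}]. \]
\end{theorem}

\subsection{A family of beams}
Fix a smooth $\chi\geq0$ with support in the unit ball of $\R^{d-1}$ and $\int\chi=1$. For $w\geq2$ and $x=(x_1,x')$ we set
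\[ X:=\Big(\frac{x_1}{w^2},\frac{x'}{w}\Big),\qquad p_w(\vartheta):=w^2\Big(\sqrt{1-|\vartheta|^2/w^2}-1\Big),\qquad p_\infty(\vartheta):=-\tfrac12|\vartheta|^2. \]
Note that $dx=w^{d+1}dX$. For $2\leq w\leq\infty$ let
\[ A_w(X):=\int_{\R^{d-1}}\chi(\vartheta)e^{i(X_1p_w(\vartheta)+X'\cdot\vartheta)}d\vartheta. \]
On the unit ball, the functions $p_w$ are bounded in $C^\infty$, converge to $p_\infty$, and have Hessians $\leq-I$. Thus, $A_w\to A_\infty$ pointwise and $|A_w|\leq A_w(0)=1$. By stationary phase (\cite{Ste93}, Chapter VIII),
\begin{equation}
\label{eq:Adecay}
|A_w(X)|+|\nabla A_w(X)|\lesssim\jb{X}^{-\frac{d-1}{2}}\leq\jb{X}^{-1}
\end{equation}
uniformly in $w$. In the rest of this section,
\begin{equation}
\label{eq:beam}
\phi(t,x):=\epsilon\cos t\,\Re\big(e^{ix_1}A_w(X)\big),\qquad 0<\epsilon\leq\delta_0,\quad 2\leq w<\infty.
\end{equation}
With $\omega(\vartheta):=(\sqrt{1-|\vartheta|^2/w^2},\vartheta/w)\in\S^{d-1}$ we have
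\[ \phi(t,x)=\frac\epsilon2\sum_\pm\int\chi(\vartheta)\cos\big(t\pm x\cdot\omega(\vartheta)\big)d\vartheta. \]
Hence $\phi=\phi[\beta,e^{i\,\cdot}]$ for a smooth $\beta$ with $\|\beta\|_{L^1}=\epsilon$. We abbreviate $V:=V_\beta$.

\subsection{Reduction to a compact operator}
We will take $z$ of size $\epsilon^2$. Near $(\ell,\xi)=(0,0)$ the symbol of $G(z)$ has size $|z|^{-2}$, which is too large. We remove this singularity with the help of Jacobi fields. Let $J$ be the matrix solution of
\[ J''+RJ=0,\qquad J(0)=I,\qquad J'(0)=0, \]
and let $\Pi$ be the indicator function of $\{\ell=0,\ |\xi|\leq1\}$.

\begin{definition}
We set $K(z):=\sum_{\nu=0}^{d+2}W_\nu b_\nu(z;D)$, where, for $1\leq j\leq d$,
\begin{align*}
W_0&:=V, & b_0&:=(1-\Pi)G,\\
W_1&:=J(\phi)-I, & b_1&:=\Pi,\\
W_2&:=2J'(\phi)\partial_t\phi, & b_2&:=z\Pi G,\\
W_{2+j}&:=-2J'(\phi)\partial_j\phi, & b_{2+j}&:=i\xi_j\Pi G.
\end{align*}
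\end{definition}

Each $W_\nu$ is a smooth function of $(\phi,\partial\phi)$ that vanishes to second order at zero. By Eq.~\eqref{eq:Adecay}, uniformly in $\epsilon$ and $w$,
\begin{equation}
\label{eq:W}
|W_\nu|\lesssim\epsilon^2\jb{X}^{-2}.
\end{equation}

\begin{lemma}
\label{lem:red}
Let $\epsilon$ be so small that $\|J(\sigma)-I\|\leq\frac12$ for $|\sigma|\leq\epsilon$. If $\Re z>0$ and $1+K(z)$ has a nontrivial kernel, then so does $1+VG(z)$.
\end{lemma}

\begin{proof}
Since $\Box\phi=0$, we have $\Box J(\phi)=Q(\phi,\phi)J''(\phi)=-VJ(\phi)$. Therefore,
\[ (\Box_z+V)(J(\phi)f)=J(\phi)\Box_zf+2J'(\phi)\big[\partial_t\phi\,(\partial_t+z)f-\nabla\phi\cdot\nabla f\big] \]
for smooth $f$. The operator $S:=(1-\Pi(D))+J(\phi)\Pi(D)$ is invertible on $L^2$ because $\|S-1\|\leq\frac12$, and the last identity gives
\[ (\Box_z+V)SG(z)=1+K(z). \]
Let $f\neq0$ be in the kernel of $1+K(z)$. Then $v:=SG(z)f\in L^2$ is nonzero and $\Box_zv=-Vv$. Hence $v=-G(z)Vv$, and $Vv$ is a nonzero element of the kernel of $1+VG(z)$.
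\end{proof}

\begin{lemma}
\label{lem:K}
Let $\Sigma:=\{z\in\C:|\Im z|<\Re z,\ |z|<\frac12\}$. For $z\in\Sigma$ and each fixed $j\geq d+1$,
\begin{equation}
\label{eq:b}
\|b_0\|_{L^j}^j\lesssim|z|^{1-j},\qquad\|b_\nu\|_{L^j}^j\lesssim|z|^{d-j}\quad(\nu\geq1).
\end{equation}
The map $K:\Sigma\to\mathfrak S_{d+1}$ is holomorphic, and there is a $C_0>0$, independent of $\epsilon$, $w$, and $z$, such that
\begin{equation}
\label{eq:K}
\|K(z)\|\leq C_0\frac{\epsilon^2}{|z|},\qquad\|K(z)\|_{\mathfrak S_{d+1}}^{d+1}\leq C_0\,\epsilon^2w^{d+1}\Big(\frac{\epsilon^2}{|z|}\Big)^d.
\end{equation}
\end{lemma}

\begin{proof}
For $z\in\Sigma$ and $\sigma\in\R$ we have $|z+i\sigma|\gtrsim|z|+|\sigma|$. Factoring the denominator of $G$ gives
\[ |G(z;\ell,\xi)|\lesssim\big(|z|+|\ell|+|\xi|\big)^{-1}\big(|z|+\big||\ell|-|\xi|\big|\big)^{-1}. \]
For $\ell\neq0$ this yields
\begin{equation}
\label{eq:tail}
\int_{\R^d}|b_0(z;\ell,\xi)|^jd\xi\lesssim|\ell|^{d-1-j}|z|^{1-j},
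\end{equation}
which is summable in $\ell$. Moreover, $|b_0(z;0,\xi)|\lesssim\jb{\xi}^{-2}$, and $|b_\nu|\lesssim(|z|+|\xi|)^{-1}\Pi$ for $\nu\geq1$. This proves Eq.~\eqref{eq:b} and $\|b_\nu\|_{L^\infty}\lesssim|z|^{-1}$ for all $\nu$. It also shows that the symbols are holomorphic with values in $L^{d+1}$.

The remaining claims follow from Eq.~\eqref{eq:W} and the Kato-Seiler-Simon inequality
\begin{equation}
\label{eq:KSS}
\|Wb(D)\|_{\mathfrak S_j}\lesssim\|W\|_{L^j(\T\times\R^d)}\|b\|_{L^j(\Z\times\R^d)},\qquad 2\leq j<\infty.
\end{equation}
As in \cite{Sim05}, Theorem 4.1, this inequality is obtained by interpolating between the Hilbert-Schmidt and operator norms.
\end{proof}

\subsection{Spectral analysis}
The traces of the powers of $K$ have explicit limits.

\begin{proposition}
\label{prop:trace}
For every integer $j\geq d+1$ and every $\zeta>0$,
\[ \lim_{\epsilon\to0}\lim_{w\to\infty}\frac{\tr K(\epsilon^2\zeta)^j}{\epsilon^2w^{d+1}}=c_j\zeta^{1-j}, \]
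where the inner limit exists whenever $\epsilon^2\zeta<\frac12$. We have $c_j=0$ for odd $j$, and for even $j$,
\[ c_j=\frac{2|\S^{d-1}|}{(2\pi)^d}\,\frac{\tr R(0)^j}{8^j}\int_{\R^d}|A_\infty|^{2j}dX\int_\R\frac{d\sigma}{(1+\sigma^2)^{j/2}}. \]
\end{proposition}

\begin{proof}
The computation is carried out in Appendix \ref{sec:trace}.
\end{proof}

Since $R(0)$ is symmetric and nonzero, and $\|A_\infty\|_{L^\infty}=1$, we have
\begin{equation}
\label{eq:cj}
c_j\geq0,\qquad\limsup_{j\to\infty}c_j^{1/j}=\zeta_*:=\tfrac18\|R(0)\|>0.
\end{equation}

We recall the properties of the regularized determinant, see \cite{Sim05}, Chapter 9. The function $K\mapsto\det_{d+1}(1+K)$ is holomorphic on $\mathfrak S_{d+1}$ and vanishes precisely when $1+K$ has a nontrivial kernel. Its modulus is at most $\exp(C_d\|K\|_{\mathfrak S_{d+1}}^{d+1})$. If $\|K\|<1$, then
\[ \det\nolimits_{d+1}(1+K)=\exp\Big(-\sum_{j\geq d+1}\frac{(-1)^j}{j}\tr K^j\Big). \]

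\begin{proof}[Proof of Theorem \ref{thm:flat}]
Suppose that the statement fails for some $\delta$. By Lemma \ref{lem:red}, $\det_{d+1}(1+K(z))$ has no zeros in $\Sigma$, for all sufficiently small $\epsilon$ and all $w\geq2$. Since $\Sigma$ is convex, we can define holomorphic functions
\[ F_{\epsilon,w}(\zeta):=-\frac{\log\det_{d+1}(1+K(\epsilon^2\zeta))}{\epsilon^2w^{d+1}},\qquad\zeta\in\epsilon^{-2}\Sigma. \]
We choose the branch so that, on the connected set $\epsilon^{-2}\Sigma\cap\{|\zeta|>2C_0\}$,
\begin{equation}
\label{eq:Fseries}
F_{\epsilon,w}(\zeta)=\sum_{j\geq d+1}\frac{(-1)^j}{j}\,\frac{\tr K(\epsilon^2\zeta)^j}{\epsilon^2w^{d+1}}.
\end{equation}
By Eq.~\eqref{eq:K} and $|\tr K^j|\leq\|K\|^{j-d-1}\|K\|_{\mathfrak S_{d+1}}^{d+1}$, the $j$-th term is $O(2^{-j})$ on this set, uniformly in $\epsilon$ and $w$. In particular, $F_{\epsilon,w}(3C_0)$ is uniformly bounded. On all of $\epsilon^{-2}\Sigma$, Eq.~\eqref{eq:K} gives
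\[ \Re F_{\epsilon,w}(\zeta)\geq-C_dC_0|\zeta|^{-d}. \]
The Borel-Carath\'eodory inequality, applied along chains of discs, now shows that the functions $F_{\epsilon,w}$ are bounded on each compact subset of the sector $\Sigma_\infty:=\{|\Im\zeta|<\Re\zeta\}$, uniformly in $w$ and small $\epsilon$.

For real $\zeta>2C_0$ we may pass to the limit in Eq.~\eqref{eq:Fseries} term by term, using Proposition \ref{prop:trace}. We apply Vitali's theorem first as $w\to\infty$ and then as $\epsilon\to0$. This produces a holomorphic function $F$ on $\Sigma_\infty$ with
\[ F(\zeta)=\zeta P(1/\zeta)\quad\mbox{for large real }\zeta,\qquad P(\lambda):=\sum_{j\geq d+1}\frac{c_j}{j}\lambda^j. \]
By Eq.~\eqref{eq:cj}, $P$ has nonnegative coefficients and radius of convergence $1/\zeta_*\in(0,\infty)$. Pringsheim's theorem states that such a series has no holomorphic continuation to a neighborhood of $\lambda=1/\zeta_*$. But $\lambda F(1/\lambda)$, which is holomorphic on $\Sigma_\infty$, provides one. This is a contradiction.
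\end{proof}

\section{Geodesic wave maps in hyperboloidal similarity coordinates}

\subsection{The background solution}
Fix an even Schwartz function $\rho$ on $\R$ whose Fourier transform has compact support and equals $1$ near $0$. From now on, $\beta$ and $z_0$ are given by Theorem \ref{thm:flat} with $\delta:=\delta_0/(1+\|\rho\|_{L^1})$.

\begin{definition}
For $N\geq1$ we set
\begin{align*}
\psi_N^*(\sigma)&:=\sgn(\sigma)|\sigma|^{iN}, & \phi_N^*&:=\phi[\beta,\psi_N^*], & V_N^*&:=Q_\Hy(\phi_N^*,\phi_N^*)R(\phi_N^*),\\
\psi_N&:=\psi_N^*-\rho*\psi_N^*, & \phi_N&:=\phi[\beta,\psi_N], & V_N&:=Q_\Hy(\phi_N,\phi_N)R(\phi_N).
\end{align*}
\end{definition}

Both waves are bounded by $\delta_0$. By Eq.~\eqref{eq:buse}, $\phi_N^*$ is periodic in $s$ with period $T:=2\pi/N$. The wave $\phi_N$ is a finite-energy modification of it.

\begin{lemma}
\label{lem:cart}
We have $(\phi_N,\partial_t\phi_N)\in C(\R,H^r\times H^{r-1})$ for all $r<\frac d2$. The function $\phi_N$ is smooth away from $\{|x|=|t|\}$, its data at $t=0$ decay rapidly with all derivatives, and $|\partial\phi_N|\leq C_N(t+|x|)^{-1}$ for $t\geq0$.
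\end{lemma}

\begin{proof}
By homogeneity and parity, $\widehat\psi_N(\lambda)$ is a multiple of $(1-\widehat\rho(\lambda))\sgn(\lambda)|\lambda|^{-1-iN}$. This is a smooth symbol of order $-1$ that vanishes near $0$. Hence $\psi_N$ is smooth away from $0$ and decays rapidly with all derivatives. Fourier inversion and polar coordinates give the oscillatory integral
\[ \phi_N(t,x)=\frac{1}{2\pi}\Re\sum_\pm\int_{\R^d}e^{i(x\cdot\xi\pm t|\xi|)}\beta\big(\mp\tfrac{\xi}{|\xi|}\big)\widehat\psi_N(\pm|\xi|)|\xi|^{1-d}d\xi. \]
The amplitudes are smooth symbols of order $-d$ that vanish near $\xi=0$. The Sobolev regularity follows from Plancherel's theorem, and the smoothness and decay follow from nonstationary phase. For $|x|\geq t/2$ the gradient bound is Lemma \ref{lem:plane}. For $|x|\leq t/2$ it follows from $|\psi_N'(\sigma)|\leq C_N/|\sigma|$.
\end{proof}

\begin{lemma}
\label{lem:V}
The functions $\phi_N$, $\phi_N^*$, $V_N$, $V_N^*$ have bounded derivatives of every order on $\R\times\Hy^d$. Furthermore,
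\begin{equation}
\label{eq:Vdecay}
|V_N(s,y)|+|V_N^*(s,y)|\leq C|y|^{-2}
\end{equation}
with $C$ independent of $N$, and each $\nabla_\Hy^jV_N^*$ tends to zero as $|y|\to\infty$, uniformly in $s$. Finally, for each $k$,
\begin{equation}
\label{eq:Vs}
\begin{aligned}
\|V_N(s)-V_N^*(s)\|_{C^k_b(\Hy^d)}&\leq C_{N,k}e^{s/2} &&(s\leq0),\\
\|V_N(s)\|_{C^k_b(\Hy^d)}&\leq C_{N,k}e^{-s} &&(s\geq0).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The functions $\sigma\mapsto\psi_N^*(e^\sigma)$ and $\sigma\mapsto\psi_N(e^\sigma)$ have bounded derivatives of every order. Thus, the first claim follows from Eq.~\eqref{eq:buse}. Lemma \ref{lem:plane} and $|x|=e^s|y|$ give Eq.~\eqref{eq:Vdecay}.

In the rest of the proof, constants may depend on $N$. The function $\rho*\psi_N^*$ is odd and has a bounded derivative. Therefore $(\rho*\psi_N^*)(e^\sigma)$ and its $\sigma$-derivative are $O(e^\sigma)$. Since $e^{B_\omega}\leq2\jb{y}$, the difference $\phi_N-\phi_N^*$ and its first derivatives on $\R\times\Hy^d$ are $O(e^s\jb{y})$. Consequently,
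\[ |V_N-V_N^*|\lesssim\min\{e^s\jb{y},\jb{y}^{-2}\}\leq e^{2s/3}. \]
Next, $|\sigma\psi_N'(\sigma)|\lesssim\jb{\sigma}^{-2}$ implies
\[ |\partial_s\phi_N|+|\nabla_\Hy\phi_N|\lesssim\int_{\S^{d-1}}\jb{t-x\cdot\omega}^{-2}d\omega\lesssim\int_{-1}^1\jb{t-|x|c}^{-2}dc\lesssim t^{-1}\leq e^{-s}, \]
and so $|V_N|\lesssim e^{-2s}$. The statements on derivatives follow from these pointwise bounds by the interpolation inequality $\|f\|_{C^k}\lesssim\|f\|_{C^0}^{3/4}\|f\|_{C^{4k}}^{1/4}$ on unit balls of $\Hy^d$.
\end{proof}

\subsection{Perturbations of the background}
We take $\phi=\phi_N$ in Eq.~\eqref{eq:v} and multiply by $e^{2s}$. In terms of $\Phi:=(v,\partial_sv)$, the result is
\begin{equation}
\label{eq:Phi}
\partial_s\Phi=[\mb L_0+\mb L(s)]\Phi+\mb N(s,\Phi),\qquad\mb L(s)(f_1,f_2):=(0,-V_N(s)f_1).
\end{equation}
The first component of $\mb N$ is zero. The second is the right-hand side of Eq.~\eqref{eq:v} with $Q$ replaced by $Q_\Hy$. As $s\to-\infty$, the linear part approaches the $T$-periodic equation
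\begin{equation}
\label{eq:per}
\partial_s\Phi=[\mb L_0+\mb L^*(s)]\Phi,\qquad\mb L^*(s)(f_1,f_2):=(0,-V_N^*(s)f_1).
\end{equation}
Solutions are understood in the sense of Duhamel's formula.

\subsection{Spectral analysis of the periodic problem}

\begin{proposition}
\label{prop:floquet}
For all sufficiently large $N$, Eq.~\eqref{eq:per} has a nonzero solution $\Phi$ that belongs to $C(\R,\mc H^k)$ for every $k$ and satisfies $\Phi(s+T)=e^{\lambda T}\Phi(s)$, where $\Re\lambda\geq\frac N2\Re z_0-\varrho$.
\end{proposition}

\begin{proof}
In this proof, $(t,x):=(Ns,Ny)$ denote rescaled variables on $\T\times\R^d$. We set
\[ \widetilde V_N(t,x):=N^{-2}V_N^*(t/N,x/N). \]
As $N\to\infty$, we have $NB_\omega(x/N)\to-x\cdot\omega$ in $C^1_{\mathrm{loc}}$, uniformly in $\omega$. Thus, the rescaled wave $\phi_N^*$ converges to $\phi[\beta,e^{i\,\cdot}]$ in $C^1_{\mathrm{loc}}$, and $\widetilde V_N\to V_\beta$ locally uniformly. By Eq.~\eqref{eq:Vdecay}, $|\widetilde V_N|\leq C|x|^{-2}$. Hence $|V_\beta|\leq C|x|^{-2}$ and the convergence is uniform.

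The unitary map $f\mapsto N^{-d/2}\jb{x/N}^{-1/2}f(x/N)$ from $L^2(\Hy^d)$ to $L^2(\R^d)$ transforms $N^{-2}(-\Delta_\Hy-\varrho^2)$ into a self-adjoint operator $H_N\geq0$. For $\Re z>0$ let
\[ G_N(z):=\big((\partial_t+z)^2+H_N\big)^{-1} \]
on $L^2(\T\times\R^d)$. Locally uniformly in $z$, we have $|(z+i\ell)^2+\sigma^2|\gtrsim1+|\ell|+|\sigma|$ for $\sigma\in\R$. Therefore $G_N(z)$, $\partial_tG_N(z)$, and $H_N^{1/2}G_N(z)$ are bounded uniformly in $N$. Since $(\mathsf h^{jk})\geq I$, it follows that $G_N(z)$ is uniformly bounded from $L^2$ to $H^1_{\mathrm{loc}}$. The same holds for $G(z)$, and so $V_\beta G(z)$ is compact by Rellich's theorem.

For $f\in C_c^\infty(\R^d)$ we have $H_Nf\to-\Delta f$ in $L^2$. Hence bounded continuous functions of $H_N$ converge strongly to those of $-\Delta$, see \cite{ReeSim80}, Theorems VIII.20 and VIII.25. Applying this for each $\ell$, we find that $G_N(z)^*\to G(z)^*$ strongly. Consequently, for any bounded sequence $(f_N)$ in $L^2$, the sequence $(G_N(z)-G(z))f_N$ tends to zero weakly. It is bounded in $L^2$ and in $H^1_{\mathrm{loc}}$, so its product with $V_\beta$ tends to zero in $L^2$. This proves
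\begin{equation}
\label{eq:norm}
\|\widetilde V_NG_N(z)-V_\beta G(z)\|\to0.
\end{equation}
The convergence is locally uniform in $z$ by Cauchy's estimates.

The operator $1+V_\beta G(z)$ is invertible for large real $z$. By the analytic Fredholm theorem, there is a closed disc $\mc D\subset\{\Re z\geq\frac12\Re z_0\}$, centered at $z_0$, on whose boundary it is invertible. Suppose that $1+\widetilde V_NG_N(z)$ were invertible on all of $\mc D$ for a sequence $N\to\infty$. By Eq.~\eqref{eq:norm}, the inverses would be uniformly bounded on $\partial\mc D$ for large $N$, and hence at $z_0$ by the maximum principle. Then $1+V_\beta G(z_0)$ would be injective, contrary to Theorem \ref{thm:flat}. Since $\widetilde V_NG_N(z)$ is compact, we obtain for every large $N$ a point $z\in\mc D$ and an $f\neq0$ with $f+\widetilde V_NG_N(z)f=0$.

Let $\lambda:=Nz-\varrho$. We may assume $\Re\lambda>0$. The function
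\[ v(s,y):=e^{\lambda s}\jb{y}^{1/2}(G_N(z)f)(Ns,Ny) \]
is nonzero, belongs to $L^2_{\mathrm{loc}}(\R,L^2(\Hy^d))$, and solves $(\partial_s^2+2\varrho\partial_s-\Delta_\Hy)v=-V_N^*v$. By Lemma \ref{lem:S0},
\[ \Phi(s):=\int_{-\infty}^s\mb S_0(s-s')\big(0,-V_N^*(s')v(s')\big)ds' \]
defines an element of $C(\R,\mc H^0)$ with $\Phi(s+T)=e^{\lambda T}\Phi(s)$. Its first component solves the same inhomogeneous equation as $v$. The two coincide because $(\partial_t+z)^2+H_N$ is injective on periodic functions. Finally, the formula for $\Phi$ shows that $\Phi\in C(\R,\mc H^k)$ implies $\Phi\in C(\R,\mc H^{k+1})$.
\end{proof}

\subsection{Growth of the linearized flow}
We now fix an integer $k>m+\frac d2$ and an $N$ as in Proposition \ref{prop:floquet} with $\frac N2\Re z_0-\varrho>2m$. From here on, constants may depend on $k$ and $N$, and $\|\cdot\|$ is the norm of $\mc H^k$. The map $s\mapsto\mb L^*(s)$ is bounded and norm continuous. Hence Eq.~\eqref{eq:per} has a propagator $\mb U(s,s')$, $s\geq s'$, on $\mc H^k$.

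\begin{theorem}
\label{thm:lin}
There exist $\Lambda>2m$ and a real solution $\Psi\in C(\R,\mc H^k)$ of Eq.~\eqref{eq:per} such that
\[ \|\Psi(s)\|\leq e^{\Lambda s},\qquad\limsup_{s\to-\infty}e^{-\Lambda s}\|\Psi(s)\|>0,\qquad\|\mb U(s,s')\|\lesssim e^{(\Lambda+\frac14)(s-s')}. \]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:V} and Rellich's theorem, $\mb L^*(s)$ is compact. Thus, $s\mapsto\mb S_0(T-s)\mb L^*(s)$ is a norm continuous family of compact operators on $[0,T]$. It maps a bounded set into one compact set, and so
\[ \mb U(T,0)-\mb S_0(T)=\int_0^T\mb S_0(T-s)\mb L^*(s)\mb U(s,0)ds \]
is compact. By Lemma \ref{lem:S0} and the analytic Fredholm theorem, the spectrum of $\mb U(T,0)$ outside the unit disc consists of eigenvalues. Write its spectral radius as $e^{\Lambda T}$. Proposition \ref{prop:floquet} gives $\Lambda>2m$, and the bound on $\mb U$ follows from periodicity and the spectral radius formula.

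There is an eigenvalue of modulus $e^{\Lambda T}$. An eigenvector extends to a solution $\Psi_\C$ on $\R$ with $\|\Psi_\C(s+T)\|=e^{\Lambda T}\|\Psi_\C(s)\|$. A multiple of its real or imaginary part has the stated properties.
\end{proof}

\subsection{Estimates for the nonlinearity}

\begin{lemma}
\label{lem:N}
There is a $\delta_1>0$ such that $\|\mb f\|\leq\delta_1$ implies $\|f_1\|_{L^\infty}\leq\delta_0$, and
\[ \|\mb N(s,\mb f)-\mb N(s,\mb g)\|\lesssim(\|\mb f\|+\|\mb g\|)\|\mb f-\mb g\| \]
for all $s\in\R$ and all real $\mb f,\mb g$ with $\|\mb f\|,\|\mb g\|\leq\delta_1$. Moreover, $\mb N$ is continuous and $\mb N(s,\mb 0)=\mb 0$.
\end{lemma}

\begin{proof}
By Eq.~\eqref{eq:fermi} and the definition of $R$, the function $\Gamma_{bc}(\sigma e_1+v)$ vanishes at $v=0$, and $\Gamma_{11}(\sigma e_1+v)-R(\sigma)v$ vanishes there to second order. Taylor's formula therefore writes the nonlinearity as a finite sum of contractions. Each consists of a smooth function of $(\phi_N,v)$, derivatives of $\phi_N$, and at least two factors among $v$, $\partial_sv$, $\nabla_\Hy v$. All derivatives of $\phi_N$ are bounded on $\R\times\Hy^d$ by Lemma \ref{lem:V}. Since $k>\frac d2$, the claim follows from Sobolev embedding, the algebra property, and Moser's estimates.
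\end{proof}

\subsection{Construction of the nonlinear solutions}

\begin{proposition}
\label{prop:nl}
There is an $\alpha_0>0$ such that Eq.~\eqref{eq:Phi} has pairwise distinct real solutions $\Phi_\alpha\in C(\R,\mc H^k)$, $|\alpha|\leq\alpha_0$, with $\|\Phi_\alpha(s)\|\leq\delta_1$ and
\[ \|\Phi_\alpha(s)\|\lesssim|\alpha|\min\{e^{\Lambda s},e^{-s/2}\}. \]
\end{proposition}

\begin{proof}
Let $|\alpha|\leq1$ and let $s_0\leq0$ satisfy $2e^{\Lambda s_0}\leq\delta_1$. On real functions in $C((-\infty,s_0],\mc H^k)$ we use the norm $\|\Phi\|_{\mc X}:=\sup_{s\leq s_0}e^{-\Lambda s}\|\Phi(s)\|$. For $\|\Phi\|_{\mc X}\leq2$ we define
\[ \mb K(\Phi)(s):=\int_{-\infty}^s\mb U(s,s')\Big[\big(\mb L(s')-\mb L^*(s')\big)\Phi(s')+\mb N(s',\Phi(s'))\Big]ds'. \]
Eq.~\eqref{eq:Vs}, Theorem \ref{thm:lin}, Lemma \ref{lem:N}, and $\Lambda\geq\frac12$ imply
\begin{align*}
\|\mb K(\Phi)(s)-\mb K(\widetilde\Phi)(s)\|
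&\lesssim\|\Phi-\widetilde\Phi\|_{\mc X}\int_{-\infty}^se^{(\Lambda+\frac14)(s-s')}e^{(\Lambda+\frac12)s'}ds'\\
&\lesssim e^{(\Lambda+\frac12)s}\|\Phi-\widetilde\Phi\|_{\mc X}.
\end{align*}
We fix $s_0$ so negative that $\mb K$ has Lipschitz constant at most $\frac12$. Since $\mb K(\mb 0)=\mb 0$, the map $\Phi\mapsto\alpha\Psi+\mb K(\Phi)$ is a contraction of the ball $\|\Phi\|_{\mc X}\leq2|\alpha|$. Its fixed point $\Phi_\alpha$ solves Eq.~\eqref{eq:Phi} for $s\leq s_0$ and satisfies
\[ \Phi_\alpha(s)=\alpha\Psi(s)+O\big(e^{(\Lambda+\frac12)s}\big). \]
By the lower bound on $\Psi$, different values of $\alpha$ give different solutions.

For small $|\alpha|$ we continue $\Phi_\alpha$ beyond $s_0$ by the local theory for Lipschitz perturbations of a semigroup. Set $Y(s):=e^{(s-s_0)/2}\|\Phi_\alpha(s)\|$. As long as $Y\leq\delta_1$, Lemmas \ref{lem:S0} and \ref{lem:N} give
\[ Y(s)\lesssim|\alpha|+\int_{s_0}^s\Big(\|\mb L(s')\|+e^{-(s'-s_0)/2}\Big)Y(s')ds'. \]
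The factor in parentheses is integrable on $[s_0,\infty)$ by Lemma \ref{lem:V}. Hence $Y\lesssim|\alpha|$ by Gronwall's inequality. If $\alpha_0$ is small enough, this improves the assumed bound to $Y\leq\delta_1/2$, and the solution is global.
\end{proof}

\section{Proof of the main result}

\noindent Let $v_\alpha$ be the first component of $\Phi_\alpha$. Then $v_\alpha\in C(\R,H^{k+1})\cap C^1(\R,H^k)$. Differentiating the equation in $s$ and using the estimates from the proof of Lemma \ref{lem:N}, we find inductively that
\[ \partial_s^iv_\alpha\in C(\R,H^{k+1-i}),\qquad\|\partial_s^iv_\alpha(s)\|_{H^{k+1-i}}\lesssim\|\Phi_\alpha(s)\|\lesssim e^{\Lambda s} \]
for $0\leq i\leq m$. Since $k>m+\frac d2$, Sobolev embedding shows that Lemma \ref{lem:ext} applies. Thus, $v_\alpha$ extends by zero to a $C^m$ function on $\R^{1+d}$ with support in $\{|x|\leq t\}$. We define
\[ u_\alpha:=\phi_Ne_1+v_\alpha \]
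on $[0,\infty)\times\R^d$. Then $|u_\alpha|\leq2\delta_0$ and $u_0=\phi_Ne_1$. Both $v_\alpha$ and $\partial_tv_\alpha$ vanish at $t=0$. Since $m\geq d$, statements (1), (3), and (4) follow from Lemma \ref{lem:cart}.

Next, we verify that $u=u_\alpha$ is a conservative solution. As a distribution, $\Box u$ equals the continuous function $\Box v_\alpha$. For $|x|<t$, Eq.~\eqref{eq:wm} holds by Eqs.~\eqref{eq:v} and \eqref{eq:boxH}. For $|x|>t$, both of its terms vanish by Eq.~\eqref{eq:fermi}. Hence Eq.~\eqref{eq:wm} holds in the sense of distributions. Every smooth map $f$ into the chart satisfies
\[ \partial^\mu T_{\mu\nu}[f]=-g_{ab}(f)\big[\Box f^a+\Gamma^a_{ce}(f)Q(f^c,f^e)\big]\partial_\nu f^b. \]
We apply this identity to mollifications of $u$. On compact subsets of $\{t>0\}$, the mollifications of $u$, $\partial u$, and $\Box u$ are uniformly bounded and converge almost everywhere. Dominated convergence yields $\partial^\mu T_{\mu\nu}[u]=0$.

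It remains to prove (2). Suppose that $f:=u_\alpha-u_{\alpha'}$ vanishes for $t\leq t_0$, where $t_0>0$. The function $f$ is $C^2$ and supported in $\{|x|\leq t\}$. By (3) and Eq.~\eqref{eq:wm}, it satisfies $|\Box f|\lesssim|f|+|\partial f|$ on every slab $[t_0,t_1]\times\R^d$. The energy inequality and Gronwall's inequality give $f=0$ everywhere. Hence $\alpha=\alpha'$ by Proposition \ref{prop:nl}. This completes the proof of Theorem \ref{thm:main}. \qed

\appendix

\section{Proof of Proposition \ref{prop:trace}}
\label{sec:trace}

\noindent We use the notation of Section \ref{sec:flat}. For $\kappa=(\kappa_0,\kappa_1)\in\Z^2$ we set $E_\kappa:=e^{i(\kappa_0t+\kappa_1x_1)}$, and we identify $\kappa$ with $(\kappa_0,\kappa_1e_1)\in\Z\times\R^d$. Given $\kappa^1,\dots,\kappa^j\in\Z^2$, we write $\bar\kappa^i:=\kappa^{i+1}+\dots+\kappa^j$, so that $\bar\kappa^j=0$. We begin with a standard limit formula of Szeg\H o type.

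\begin{lemma}
\label{lem:szego}
Let $j\geq2$. For $1\leq i\leq j$, let $a_i\in L^j(\R^d)$ be matrix valued, let $f_i\in L^j(\Z\times\R^d)$ be scalar, and let $\kappa^i\in\Z^2$. If $\sum_i\kappa^i=0$, then
\[ \lim_{w\to\infty}\frac{1}{w^{d+1}}\tr\prod_{i=1}^ja_i(X)E_{\kappa^i}f_i(D)=\frac{1}{(2\pi)^d}\int_{\R^d}\tr(a_1\cdots a_j)\int_{\Z\times\R^d}\prod_{i=1}^jf_i(\cdot+\bar\kappa^i). \]
Otherwise, the limit is zero.
\end{lemma}

\begin{proof}
By Eq.~\eqref{eq:KSS} and H\"older's inequality, both sides are bounded by $C\prod_i\|a_i\|_{L^j}\|f_i\|_{L^j}$, uniformly in $w$. We may therefore assume that $\widehat a_i$ and $f_i$ are smooth and compactly supported. Let $Z_w:=\mathrm{diag}(w^2,w,\dots,w)$. In Fourier variables, the $i$-th factor is a Hilbert-Schmidt operator with kernel
\[ (2\pi)^{-d}w^{d+1}\,\widehat a_i\big(Z_w(\xi_{i-1}-\xi_i-\kappa^i_1e_1)\big)\,\delta_{\ell_{i-1},\ell_i+\kappa^i_0}\,f_i(\ell_i,\xi_i). \]
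The trace is obtained by integrating the matrix trace of the product of these kernels, with $(\ell_0,\xi_0)=(\ell_j,\xi_j)$. If $\sum_i\kappa^i\neq0$, the product vanishes for large $w$.

Otherwise, the arguments $\vartheta_i$ of the $\widehat a_i$ sum to zero, and $(\ell_i,\xi_i)=(\ell_j,\xi_j)+\bar\kappa^i+(0,O(w^{-1}))$ on the support. We use $\vartheta_2,\dots,\vartheta_j$ as variables instead of $\xi_1,\dots,\xi_{j-1}$, which produces the factor $w^{-(d+1)(j-1)}$. The claim follows from dominated convergence and the identity $(\widehat a_1*\dots*\widehat a_j)(0)=(2\pi)^{d(j-1)}\int a_1\cdots a_j$.
\end{proof}

Now fix $j\geq d+1$ and $\zeta>0$, and set $z:=\epsilon^2\zeta<\frac12$.

\subsection{The limit $w\to\infty$}
For $A\in\C$ with $|A|\leq1$, let $\mc W_\nu(t,x_1,A)$ be the coefficient $W_\nu$ that belongs to the plane standing wave $\epsilon\cos t\,\Re(e^{ix_1}A)$. In Eq.~\eqref{eq:beam}, a derivative that falls on $A_w(X)$ gains a factor $w^{-1}$. Hence Eq.~\eqref{eq:Adecay} gives
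\[ |W_\nu-\mc W_\nu(t,x_1,A_\infty(X))|\lesssim\jb{X}^{-1}|A_w(X)-A_\infty(X)|+w^{-1}\jb{X}^{-2}. \]
By dominated convergence, the $L^j(\T\times\R^d)$ norm of the right-hand side is $o(w^{(d+1)/j})$. In view of Eq.~\eqref{eq:KSS}, we may replace $W_\nu$ by $\mc W_\nu(t,x_1,A_\infty(X))$ when computing the limit.

Every derivative of $\mc W_\nu$ in $(t,x_1)$ is $O(\epsilon^2|A|^2)$. Thus,
\begin{equation}
\label{eq:fourier}
\mc W_\nu=\sum_{\kappa\in\Z^2}\mc W_{\nu,\kappa}(A)E_\kappa,\qquad|\mc W_{\nu,\kappa}(A)|\lesssim\epsilon^2|A|^2\jb{\kappa}^{-3}.
\end{equation}
This bound allows us to apply Lemma \ref{lem:szego} term by term. We obtain
\begin{equation}
\label{eq:sum}
\begin{split}
\lim_{w\to\infty}\frac{\tr K(z)^j}{\epsilon^2w^{d+1}}=\frac{\zeta^{1-j}}{(2\pi)^d}\sum_{\nu_1,\dots,\nu_j}\ \sum_{\kappa^1+\dots+\kappa^j=0}
&\Big[\epsilon^{-2j}\int_{\R^d}\tr\prod_{i=1}^j\mc W_{\nu_i,\kappa^i}(A_\infty)\Big]\\
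&\times\Big[z^{j-1}\int_{\Z\times\R^d}\prod_{i=1}^jb_{\nu_i}(z;\cdot+\bar\kappa^i)\Big].
\end{split}
\end{equation}

\subsection{The limit $\epsilon\to0$}
The first bracket in Eq.~\eqref{eq:sum} is $O(\prod_i\jb{\kappa^i}^{-3})$ by Eq.~\eqref{eq:fourier}. The second is $O(1)$ by Eq.~\eqref{eq:b} and H\"older's inequality. Both bounds are uniform in $\epsilon$, so we may again take the limit in each term. By Eq.~\eqref{eq:b}, the second bracket tends to zero unless all $\nu_i=0$.

For $\phi=\epsilon\cos t\,\Re(e^{ix_1}A)$ we have
\[ Q(\phi,\phi)=\tfrac12\epsilon^2\big[\Re(A^2e^{2ix_1})-|A|^2\cos2t\big],\qquad R(\phi)=R(0)+O(\epsilon). \]
Thus, $\epsilon^{-2}\mc W_{0,\kappa}(A)\to0$ unless $\kappa\in\{(\pm2,0),(0,\pm2)\}$, and
\begin{equation}
\label{eq:res}
\epsilon^{-2}\mc W_{0,(\pm2,0)}(A)\to-\tfrac14|A|^2R(0).
\end{equation}
It therefore suffices to consider terms in which all $\nu_i=0$ and all $\kappa^i\in\{(\pm2,0),(0,\pm2)\}$.

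By Eq.~\eqref{eq:tail}, we can take the limit in the second bracket separately for each $\ell\in\Z$. For $\ell\neq0$,
\[ |b_0(z;\ell,\xi)|^{-2}=(|\xi|^2-\ell^2+z^2)^2+4\ell^2z^2. \]
As $z\to0$, the finite measures $z^{j-1}|b_0(z;\ell,\xi)|^jd\xi$ are therefore tight and converge weakly to a multiple of the surface measure on $\{|\xi|=|\ell|\}$. For $\ell=0$ their mass tends to zero. By H\"older's inequality, the contribution of $\ell$ thus vanishes in the limit if $\ell+\bar\kappa_0^i=0$ for some $i$. Otherwise, the $i$-th factor concentrates on the sphere
\[ S_i:=\{\xi\in\R^d:|\xi+\bar\kappa^i_1e_1|=|\ell+\bar\kappa^i_0|\}. \]

Suppose that $S_i\neq S_{i'}$ for some $i$ and $i'$. We split $\R^d$ into the closed $\gamma$-neighborhood of $S_i$ and its complement, and apply H\"older's inequality on each part. On the complement, the normalized $L^j$ norm of the $i$-th factor tends to zero. On the neighborhood, the upper limit of the normalized $L^j$ norm of the $i'$-th factor tends to zero with $\gamma$, because $S_i\cap S_{i'}$ has zero surface measure. Hence this contribution vanishes as well.

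In the remaining cases all the spheres coincide. Equality of the centers forces $\kappa^i=(\pm2,0)$ for all $i$. The numbers $\ell+\bar\kappa_0^i$ then have the same modulus, and cyclically consecutive ones differ by $2$. So they alternate between $1$ and $-1$. This is impossible for odd $j$, which gives $c_j=0$. For even $j$ there are exactly two possibilities, corresponding to $\ell=\pm1$. For each of them, the substitution $|\xi|^2-1+z^2=2z\sigma$ shows that the second bracket has the limit
\[ \lim_{z\to0}z^{j-1}\int_{\R^d}\big[(|\xi|^2-1+z^2)^2+4z^2\big]^{-j/2}d\xi=\frac{|\S^{d-1}|}{2^j}\int_\R\frac{d\sigma}{(1+\sigma^2)^{j/2}}. \]
By Eq.~\eqref{eq:res}, the first bracket converges to $4^{-j}\tr R(0)^j\int|A_\infty|^{2j}$. Inserting these limits into Eq.~\eqref{eq:sum} gives the stated value of $c_j$. \qed

\end{document}
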